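\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{geometry,amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\dv}{div}
\newcommand{\Sp}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\ff}{\mathbf f}
\newcommand{\uu}{\mathbf u}
\allowdisplaybreaks
\begin{document}

\title[Minimal hypersurfaces with few constant mean curvatures]{Classification of closed minimal hypersurfaces with $O(\log n)$ constant mean curvatures in $\mathbb S^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed immersed minimal hypersurface of the unit sphere $\Sp^{n+1}$ is isoparametric as soon as its first $C_0\log n$ mean curvatures are constant, where $C_0$ is an absolute constant. The squared norm of its second fundamental form is then $0$, $n$, $2n$, $3n$ or $5n$. Nothing is assumed about the sign of the scalar curvature, the multiplicities of the principal curvatures, or embeddedness. The theorem of Tang and Yan on Chern's conjecture requires $n-1$ constant mean curvatures and nonnegative scalar curvature.
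\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The rigidity theory of minimal hypersurfaces in spheres goes back to a theorem of Simons from 1968. All hypersurfaces below are connected and immersed, and $S$ is the squared norm of the second fundamental form.

\begin{theorem}[Simons \cite{Si}]
A closed minimal hypersurface $M^n$ of the unit sphere $\Sp^{n+1}$ satisfies $\int_M S(S-n)\geqslant0$. Hence $0\leqslant S\leqslant n$ forces $S\equiv0$ or $S\equiv n$.
\end{theorem}

The hypersurfaces with $S\equiv n$ are the Clifford products \cite{CdCK,La}. Since the scalar curvature equals $n(n-1)-S$, these results suggested the following problem.

\begin{conjecture}[Chern's Conjecture \cite{CdCK}]
In each dimension $n$, the constants which occur as the scalar curvature of a closed minimal hypersurface of $\Sp^{n+1}$ form a discrete set.
\end{conjecture}

Peng--Terng \cite{PT} found a second gap above $S=n$. After many improvements, Li--Xu--Xu--Zhao \cite{LXXZ} have shown that a constant $S>n$ exceeds $\frac85n$. Write $f_k=\sum_i\lambda_i^k$ for the power sums of the principal curvatures. When $f_3$ is constant as well, the sharp bound $S\geqslant2n$ is due to Guan \cite{Gu} and to Ge--Tan--Yan--Zhang (see \cite{LXXZ}). For embedded hypersurfaces with constant $S$ and $f_3$, Tan--Tang--Xie--Yan \cite{TTXY} proved that the set of values of $S$ is locally finite.

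The only known examples with constant $S$ are isoparametric, that is, their principal curvatures are constant. For these, $S=(g-1)n$, where $g$ is the number of distinct principal curvatures \cite{PT}, and $g\in\{1,2,3,4,6\}$ by M\"unzner \cite{M1,M2}. The strong form of the conjecture says that there are no others.

\begin{conjecture}\label{strong}
Every closed minimal hypersurface of $\Sp^{n+1}$ with constant scalar curvature is isoparametric.
\end{conjecture}

Chang \cite{Ch} settled the case $n=3$. In higher dimensions one usually assumes that further mean curvatures $H_k$, the normalized elementary symmetric functions of the $\lambda_i$, are constant. By Newton's formulas, $H_1,\dots,H_K$ are constant exactly when $f_1,\dots,f_K$ are. For $n=4$, Deng--Gu--Wei \cite{DGW} treated $H_3=0$, and their result was recently extended as follows.

\begin{theorem}[He--Xu--Zhao \cite{HXZ}]\label{hxz}
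A closed minimal hypersurface of $\Sp^5$ on which $H_2$ and $H_3$ are constant is isoparametric.
\end{theorem}

The same holds with $H_4$ in place of $H_3$ \cite{GLLY,DK}. In arbitrary dimension, the method of de Almeida--Brito \cite{AB} was developed by Tang--Wei--Yan \cite{TWY} and led to the next theorem.

\begin{theorem}[Tang--Yan \cite{TY}]\label{ty}
A closed hypersurface of $\Sp^{n+1}$, $n\geqslant4$, with nonnegative scalar curvature and constant $H_1,\dots,H_{n-1}$ is isoparametric.
\end{theorem}

There are also results under restrictions on the multiplicities of the principal curvatures; see Tao \cite{Tao} and Cheng--Chen--Li \cite{CCL}. In Theorems \ref{hxz} and \ref{ty} the characteristic polynomial has a single unknown coefficient, and the proofs depend on this. We show that all but logarithmically many of the coefficients may be left unknown.

\begin{theorem}\label{main}
There is an absolute constant $C_0$ with the following property. Let $M^n$, $n\geqslant2$, be a closed immersed minimal hypersurface of $\Sp^{n+1}$. If $f_k$ is constant for every $k\leqslant C_0\log n$, then $M^n$ is isoparametric. In particular, $S\in\{0,n,2n,3n,5n\}$.
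\end{theorem}

\begin{remark}
For minimal hypersurfaces of large dimension, Theorem \ref{main} removes the curvature hypothesis from Theorem \ref{ty} and reduces the number of constant functions from $n-1$ to $O(\log n)$. It does not settle Conjecture \ref{strong}, where only $f_2$ is given. We have not computed $C_0$, and the statement is trivial when $n\leqslant C_0\log n$. In particular it does not contain Theorem \ref{hxz}.
\end{remark}

\begin{remark}
The proof makes the theory of Cartan \cite{Ca} and M\"unzner \cite{M1,M2} stable under perturbation. Cartan's identity, the reflection of focal points along a curvature circle, and the construction of the Cartan--M\"unzner polynomial are theirs; see also \cite{CR}. We use Simons' identity on an almost convex parallel hypersurface, in the spirit of Nomizu--Smyth \cite{NS}. The main new step separates the principal curvatures near the largest one from the others, by a gap that is independent of $n$. An almost volume preserving flow produces approximate curvature circles through most points. The antipodal points of these circles define a vector field, and integrating its divergence shows that the gap contains no principal curvature at all.
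\end{remark}

Section 2 collects formulas and analytic estimates. In Section 3 we study the largest principal curvature. In Section 4 we apply the result on both sides of the hypersurface and prove Theorem \ref{main}.

\section{Preliminaries}

We shall rescale, so let $x:M^n\to\Sp^{n+1}_c\subset\R^{n+2}$ be a closed minimal hypersurface of the sphere of curvature $c>0$. Passing to a double cover, we take a unit normal $\nu$. The shape operator $h=-d\nu$ is identified with the second fundamental form, and its eigenvalues are $\lambda_1\geqslant\dots\geqslant\lambda_n$. Let $\Sigma\subset\R$ be the set of all values of all $\lambda_i$, and let $\Sigma_\varrho$ be its open $\varrho$-neighborhood in $\mathbb C$.

The tensor $\nabla h=(h_{ijk})$ is symmetric. The Gauss equation and the Ricci identity give, for unit vectors $e,v$,
\begin{equation}\label{comm}
\nabla^2_{ee}h(v,v)-\nabla^2_{vv}h(e,e)=h(e,e)|hv|^2-h(v,v)|he|^2+c\,h(v,v)-c\,h(e,e).
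\end{equation}
In a principal frame, $h_{iijj}-h_{jjii}=(\lambda_i-\lambda_j)(c+\lambda_i\lambda_j)$. Taking a trace gives $\Delta h=(nc-S)h$. If $S$ is constant, then
\begin{equation}\label{simons}
|\nabla h|^2=-\sum_{i<j}(\lambda_i-\lambda_j)^2(c+\lambda_i\lambda_j).
\end{equation}

For a function $\phi$ write $\phi_i=\phi(\lambda_i)$ and $\phi[i,j]=(\phi_i-\phi_j)/(\lambda_i-\lambda_j)$, which means $\phi'(\lambda_i)$ when $\lambda_i=\lambda_j$. Then $\nabla_k\phi(h)_{ij}=\phi[i,j]h_{ijk}$. If $\Phi'=\phi$, we have
\begin{equation}\label{trace}
\nabla_k\tr\Phi(h)=\sum_i\phi_ih_{iik},\qquad
\nabla^2_{kk}\tr\Phi(h)=\sum_i\phi_ih_{iikk}+\sum_{i,j}\phi[i,j]h_{ijk}^2 .
\end{equation}
We put $\sn t=\sin(\sqrt c\,t)/\sqrt c$, $\cs t=\cos(\sqrt c\,t)$ and $\ct=\cs/\sn$.

From now on $n$ is larger than a suitable absolute constant, and $C$ denotes absolute constants which may change from line to line. Given $\sigma\geqslant0$, we write $O_*(\sigma)$ for a quantity bounded by
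\[
\big(n\log(3+1/\sigma)\big)^C\sigma,
\]
with $O_*(0)=0$. The notation $X\approx Y$ means $X-Y=O_*(\sigma)$.

\begin{lemma}\label{analytic}
If $c\leqslant1$ and $|\lambda_i|\leqslant n^3$, then $|\nabla^kh|\leqslant n^4R^kk!/(k+1)^2$ for all $k\geqslant0$, where $R=n^C$.
\end{lemma}

\begin{proof}
We use Bernstein's method. Let $M_k=\max|\nabla^kh|$ and let $\bar M_k$ be the asserted bound, so that $M_0\leqslant\bar M_0$. Commuting $\Delta$ with one derivative of a tensor $T$ of rank $s$ produces $O(s)$ contractions of $\mathrm{Rm}\otimes\nabla T$ and $\nabla\mathrm{Rm}\otimes T$. Doing this $k$ times, and using the Gauss equation and the formula for $\Delta h$, we get
\[
|\Delta\nabla^kh|\leqslant n^C(k+1)^2\Big(M_k+\sum_{i+j+l=k}\frac{k!}{i!\,j!\,l!}M_iM_jM_l\Big).
\]
Suppose $M_j\leqslant\bar M_j$ for $j<k$. Since $\sum_{i+j+l=k}((i+1)(j+1)(l+1))^{-2}\leqslant C(k+1)^{-2}$,
\[
|\Delta\nabla^kh|\leqslant\alpha(M_k+\bar M_k),\qquad|\Delta\nabla^{k-1}h|\leqslant\alpha\bar M_{k-1},
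\]
where $\alpha=n^Ck^2$ does not depend on $R$. At a maximum point of $|\nabla^kh|^2+8\alpha|\nabla^{k-1}h|^2$ we therefore have $|\nabla^kh|^2\leqslant\frac18M_k(M_k+\bar M_k)+\alpha\bar M_{k-1}^2$. Hence
\[
M_k^2\leqslant\tfrac18M_k(M_k+\bar M_k)+9\alpha\bar M_{k-1}^2 .
\]
As $\bar M_k\geqslant\frac14Rk\bar M_{k-1}$, we can choose $R=n^C$ so that the last term is at most $\frac12\bar M_k^2$ for all $k$. Then $M_k\leqslant\bar M_k$.
\end{proof}

\begin{lemma}\label{interp}
Let $u$ be holomorphic with $|u|\leqslant1$ on $|\tau|\leqslant2r$, and let $|u|\leqslant\sigma\leqslant\frac13$ on $[-r,r]$, where $\sigma>0$. Then $|u^{(k)}(0)|\leqslant2\sigma\big(9r^{-1}\log^2(1/\sigma)\big)^k$ for $k\leqslant2\log(1/\sigma)$.
\end{lemma}

\begin{proof}
The Taylor polynomial of degree $\lceil2\log(1/\sigma)\rceil$ is bounded by $2\sigma$ on $[-r,r]$. Apply Markov's inequality $k$ times.
\end{proof}

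By Lemma \ref{analytic}, along a unit speed geodesic and in a parallel frame, $h(\tau)$ extends holomorphically to $|\tau|<1/R$, with $|h(\tau)-h(0)|\leqslant n^4R|\tau|$. Suppose $\Phi$ is holomorphic and bounded by $n^C$ on $\Sigma_\varrho$, where $\varrho\geqslant1/n$. By Cauchy's formula, $\Phi(h(\tau))$ is holomorphic and bounded by $n^C$ for $|\tau|\leqslant n^{-C}$. So if $T=\Phi(h)$ or $T=\tr\Phi(h)-\mathrm{const}$, Lemma \ref{interp} gives
\begin{equation}\label{small}
T\approx0\ \text{on }M\quad\Longrightarrow\quad\nabla_vT\approx0,\quad\nabla^2_{vv}T\approx0\quad\text{for all unit vectors }v.
\end{equation}

\begin{lemma}\label{walsh}
Let $E\subset[-10,10]$ be compact and $0<\varrho<1$. Let $\Phi$ be holomorphic with $|\Phi|\leqslant1$ on the complex $\varrho$-neighborhood of $E$. For each $K$ there is a polynomial $Q$ of degree at most $K$ with $|\Phi'-Q'|\leqslant C_\varrho\exp(-K/C_\varrho)$ on $E$, where $C_\varrho$ depends only on $\varrho$.
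\end{lemma}

\begin{proof}
Let $E'$ be the union of the closed axis-parallel squares of side $\varrho/2$ centered at those points of $\frac\varrho4\mathbb Z$ which lie within $\varrho/8$ of $E$. Its complement is connected, and $\Phi$ is holomorphic on its $\varrho/4$-neighborhood. The Bernstein--Walsh theorem \cite{Wa} approximates $\Phi$ on $E'$ at a geometric rate, with constants depending only on $E'$ and $\varrho$. Only finitely many sets $E'$ occur. Cauchy's estimate gives the bound on the derivative.
\end{proof}

Finally, we recall the topological theorem behind the restriction on $g$.

\begin{theorem}[M\"unzner \cite{M2}; see {\cite[Chapter 3]{CR}}]\label{munzner}
Suppose a closed connected embedded hypersurface divides $\Sp^{n+1}$ into two smooth ball bundles over closed manifolds of dimensions $n-m_+$ and $n-m_-$, where $m_\pm\geqslant1$. Then $2n/(m_++m_-)\in\{1,2,3,4,6\}$.
\end{theorem}

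\section{The largest principal curvature}

In this section $M$ has constant $S$ and is not isoparametric. Let $\lambda=\max_M\lambda_1>0$, attained at $p_0$. We scale so that
\[
c+\lambda^2=1 .
\]
By minimality $|\lambda_i|\leqslant n$, so Lemma \ref{analytic} applies. Put $D=\lambda-h$, $d_i=\lambda-\lambda_i\geqslant0$ and $\kappa_i=c+\lambda\lambda_i=1-\lambda d_i$. Then
\begin{equation}\label{basic}
\sum_id_i=n\lambda,\qquad\sum_i\kappa_i=nc,\qquad c+\lambda_i\lambda_j=\kappa_i\kappa_j+c\,d_id_j .
\end{equation}
We also regard $d$ and $\kappa$ as functions of a principal curvature.

\begin{theorem}\label{end}
There are absolute constants $\varrho\in(0,\frac1{100})$ and $L_0$ with the following property. Suppose that $0\leqslant\sigma\leqslant n^{-L_0}$ and
\begin{equation}\label{hyp}
\osc_M\tr\Phi(h)\leqslant\sigma\quad\text{for every holomorphic $\Phi$ with $|\Phi|\leqslant1$ on $\Sigma_\varrho$.}
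\end{equation}
Then there is an integer $m$, $1\leqslant m<n$, such that:
\begin{enumerate}
\item[(i)] everywhere on $M$, $d_i\approx0$ for $i\leqslant m$ and $d_i>\frac15$ for $i>m$;
\item[(ii)] for each $p\in M$ there is $q\in M$ such that
\[
\frac{\kappa_i}{d_i}(p)\approx-\frac{\kappa_j}{d_j}(q)\qquad\text{whenever }m<i,j\leqslant n,\ \ i+j=n+m+1 .
\]
\end{enumerate}
\end{theorem}

We shall choose small absolute constants $\varepsilon,\theta$ in Lemma \ref{gap}, then $\eta<\frac1{100}$ in Lemma \ref{circles}, and we set $\varrho=\eta/2$. In Lemmas \ref{weights}--\ref{gap} the constants $C$ do not depend on these choices. We take $L_0$ so large that the quantities $O_*(\sigma)$ occurring there are $o(1)$ as $n\to\infty$.

If $\phi$ is holomorphic and bounded by $n^C$ on $\Sigma_\varrho$, it has a primitive of the same kind. So \eqref{trace}, \eqref{small} and \eqref{hyp} give
\begin{equation}\label{diff}
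\sum_i\phi_ih_{iik}\approx0,\qquad\sum_i\phi_ih_{iikk}+\sum_{i,j}\phi[i,j]h_{ijk}^2\approx0 .
\end{equation}
These relations are pointwise and uniform in $\phi$, so $\phi$ may depend on the point and on $k$. In particular,
\begin{equation}\label{divfree}
(\dv\phi(h))_k=\sum_i\phi[i,k]h_{iik}\approx0 .
\end{equation}

\subsection{Cartan's inequality and Simons' identity}

The first lemma is a one-sided form of Cartan's identity.

\begin{lemma}\label{cartan}
Let $\phi=\Phi'$ be smooth and nonnegative near the principal curvatures at $p_0$. Suppose that all divided differences of $G(d)=d^2\phi(\lambda-d)$ at pairs of the numbers $d_j(p_0)$, equal or not, are nonnegative. Then at $p_0$
\[
\sum_j\phi_jd_j\kappa_j\leqslant-\nabla^2_{11}\tr\Phi(h).
\]
\end{lemma}

\begin{proof}
Since $D\geqslant0$ on $M$ and $d_1(p_0)=0$, we have $h_{1jk}=0$ whenever $d_k=0$. Along the geodesic in the direction $e_j$, evaluate $D$ on $e_1+\tau\sum_{d_k>0}d_k^{-1}h_{1jk}e_k$, using a parallel frame. The coefficient of $\tau^2$ is nonnegative, which gives $h_{11jj}\leqslant-2\sum_{d_k>0}h_{1jk}^2/d_k$. By \eqref{comm}, $h_{jj11}=h_{11jj}-d_j\kappa_j$. So \eqref{trace} yields
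\[
\nabla^2_{11}\tr\Phi(h)+\sum_j\phi_jd_j\kappa_j\leqslant\sum_{d_j,d_k>0}\Big(\phi[j,k]-\frac{\phi_j}{d_k}-\frac{\phi_k}{d_j}\Big)h_{1jk}^2 .
\]
The bracket equals $-\frac1{d_jd_k}\frac{G(d_j)-G(d_k)}{d_j-d_k}\leqslant0$.
\end{proof}

Set
\[
B=\frac1{d+\eta},\qquad s_l=\sum_i\kappa_i^2B_i^l,\qquad I=\sum_i\kappa_i^2d_iB_i^2=s_1-\eta s_2,\qquad\mu=\eta^2s_2(p_0)\geqslant1 .
\]
The number $\mu$ is a weighted count of the principal curvatures near $\lambda$.

\begin{lemma}\label{weights}
We have $I(p_0)+\frac12nc\lambda\leqslant3\mu$. At every point of $M$,
\[
\eta^2s_2=\mu+o(1),\qquad I\leqslant4\mu,\qquad\sum_{i,j,k}h_{ijk}^2B_i^2B_j^2B_k^2\leqslant3\mu^2\eta^{-3}.
\]
\end{lemma}

\begin{proof}
Let $z=1+\lambda\eta$ and $B_0=\lambda/z\leqslant1$. Then $y:=B-B_0=\kappa B/z$. Apply Lemma \ref{cartan} with $\phi=B^2$, so that $G=(1-\eta B)^2$. We have $\kappa dB^2=\kappa^2dB^2+\lambda\kappa G$ and $|G-z^{-2}|\leqslant2\eta|y|$. With \eqref{basic} this gives, at $p_0$,
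\[
I+nc\lambda z^{-2}\leqslant2\eta s_1+o(1)=2\mu+2\eta I+o(1).
\]
The first assertion follows, and \eqref{hyp} gives the next two.

Multiply the second relation in \eqref{diff} by $B_k^2$ for $\phi=B^3$, and by $B_k^3$ for $\phi=B^2$. Subtract and sum over $k$. Since $B[i,j]=B_iB_j$, the coefficient of $h_{ijk}^2$ becomes $B_i^2B_j^2B_k^2$ after symmetrization. By \eqref{comm} and \eqref{basic},
\begin{align*}
\sum_{i,j,k}h_{ijk}^2B_i^2B_j^2B_k^2&\approx-\frac12\sum_{i,k}B_iB_k(B_i-B_k)^2(\kappa_i\kappa_k+c\,d_id_k)\\
&\leqslant z^2\Big[\Big(\sum y_i^2\Big)^2-\sum y_i\sum y_i^3\Big].
\end{align*}
Here
\[
z^2\sum y_i=s_1+zB_0nc\geqslant s_1,\qquad z^2\sum y_i^2=s_2,\qquad z^2\sum y_i^3=s_3-B_0s_2 .
\]
We have $s_1\leqslant2\mu/\eta\leqslant s_2$ and $s_1s_3\geqslant s_2^2$, so $s_3-B_0s_2\geqslant0$. The upper bound above is therefore at most $z^{-2}(s_2^2-s_1s_3+B_0s_1s_2)\leqslant s_1s_2$. This proves the last assertion.
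\end{proof}

\subsection{Approximate curvature circles}

Define maps $M\to\R^{n+2}$ by
\[
\ff=\lambda x+\nu,\qquad\uu=\lambda\nu-cx,\qquad\text{so that}\quad d\ff=D,\quad d\uu=-\kappa(h).
\]
The point $\ff$ lies at distance $r$ along the normal geodesic, where $\sn r=1$, $\cs r=\lambda$ and $1\leqslant r\leqslant\pi/2$. The vector $\uu$ is the unit tangent of that geodesic at $\ff$. Call $p\in M$ \emph{good} if there are a unit vector $v\in T_pM$ and a path $\gamma:[-\pi,\pi]\to M$ with $\gamma(0)=p$ and
\begin{equation}\label{good}
|\ff(\gamma(\tau))-\ff(p)|+|\uu(\gamma(\tau))-\cos\tau\,\uu(p)-\sin\tau\,v|\leqslant\varepsilon\qquad(|\tau|\leqslant\pi).
\end{equation}
Let $\mathcal G$ be the closure of the set of good points.

\begin{lemma}\label{circles}
Given $\varepsilon,\theta\in(0,1)$, if $\eta$ is small enough and $n$ is large, then $\operatorname{Vol}(M\setminus\mathcal G)\leqslant C\theta\operatorname{Vol}(M)$.
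\end{lemma}

\begin{proof}
Let $\chi=\eta\kappa B/(1+d)$. Then $\chi/\eta$ is a linear combination of $B$ and $(1+d)^{-1}$ with bounded coefficients. Together with Lemma \ref{weights}, this gives
\[
|\chi_i|\leqslant\eta B_i,\quad|\chi[i,k]|\leqslant C\eta B_iB_k,\quad\frac\mu2\leqslant\sum\chi_i^2\leqslant2\mu,\quad\sum d_i^2\chi_i^2\leqslant4\eta^2\mu .
\]
Give $TM$ the probability measure for which the base point is uniformly distributed and $\xi\in T_pM$ is a standard Gaussian vector. Consider the flow
\[
\dot p=e:=\mu^{-1/2}\chi(h)\xi,\qquad\nabla_t\xi=0 .
\]
It preserves $|\xi|$, and its divergence is $\mu^{-1/2}\langle\dv\chi(h),\xi\rangle$. The invariant set $\{|\xi|\leqslant n\}$ has probability $1-o(1)$. By \eqref{divfree}, on this set the flow changes the measure by a factor at most $2$ for $|t|\leqslant\pi/\theta$.

We estimate two expectations over a fixed base point. First, $\mathbb E|De|^2\leqslant4\eta^2$. Next,
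\[
(\nabla_te)_i=\mu^{-1}\sum_{j,k}\chi_j\,\chi[i,k]\,h_{ijk}\,\xi_j\xi_k .
\]
The trace of this quadratic form is $\mu^{-1}\sum_j\chi_j\chi[i,j]h_{jji}\approx0$, by \eqref{diff}. The formula for Gaussian fourth moments and Lemma \ref{weights} now give
\[
\mathbb E|\nabla_te|^2\leqslant2\mu^{-2}\sum_{i,j,k}\chi_j^2\chi[i,k]^2h_{ijk}^2+o(1)\leqslant C\eta .
\]
For the speed, we have $\mathbb P(|e|>1/\theta)\leqslant2\theta^2$ and
\[
\mathbb P(|e|<\theta)\leqslant3\,\mathbb E\exp(-|e|^2/\theta^2)=3\prod_i\Big(1+\frac{2\chi_i^2}{\mu\theta^2}\Big)^{-1/2}\leqslant3\theta .
\]
Suppose $\eta\leqslant\theta^8$. Then, outside a set of probability $C\theta$, the trajectory satisfies
\[
\theta\leqslant v_0:=|e(0)|\leqslant\frac1\theta,\qquad\int_{-\pi/\theta}^{\pi/\theta}\big(|De|+|\nabla_te|\big)\,dt\leqslant\eta^{1/4}.
\]
In $\R^{n+2}$ we have
\[
\dot\ff=De,\qquad\dot\uu=-e+\lambda De,\qquad\dot e=|e|^2\uu+\nabla_te-\langle De,e\rangle\nu .
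\]
Also $\big||e|-v_0\big|\leqslant\eta^{1/4}$. So, up to errors at most $C\theta^{-C}\eta^{1/4}$, the point $\ff$ is constant and
\[
\uu(t)=\cos(v_0t)\,\uu(0)-\sin(v_0t)\,e(0)/v_0\qquad(|t|\leqslant\pi/v_0).
\]
For small $\eta$, the starting point of such a trajectory is good.
\end{proof}

\subsection{A gap in the principal curvatures}

\begin{lemma}\label{gap}
For suitable absolute constants $\varepsilon$ and $\theta$, no $d_i$ takes a value in $[\frac1{25},\frac15]$.
\end{lemma}

\begin{proof}
\textbf{Step 1: a collar.} Define
\[
\Psi:M\times(0,1)\to\Sp^{n+1}_c,\qquad\Psi(q,t)=\cs t\;\ff(q)-\sn t\;\uu(q).
\]
Its differential multiplies $e_i$ by $\sn t+d_i\sn(r-t)>0$, so $\Psi$ is a local diffeomorphism. In the pulled back metric, $|\nabla t|=1$ and
\begin{equation}\label{hess}
-\ct(r-t)\leqslant\nabla^2t\leqslant\ct t .
\end{equation}
Let $\mathbb B_q\subset\Sp^{n+1}_c$ be the open ball of radius $\frac12$ about $\Psi(q,\frac12)$. Geodesics of length less than $\frac12$ starting at $(q,\frac12)$ remain in the collar. Hence $\Psi$ has a section $\iota_q$ over $\mathbb B_q$ which sends the center to $(q,\frac12)$ and depends continuously on $q$. Put $t_q=t\circ\iota_q$.

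\textbf{Step 2: the antipodal normal.} For the rest of this proof, $\sn$ and $\cs$ are evaluated at $\frac12$. Set
\[
x^*=\cs\cdot\ff+\sn\cdot\uu,\qquad\nu^*=-c\sn\cdot\ff+\cs\cdot\uu .
\]
Let $\rho$ be the distance to $\mathcal G$ in the Riemannian metric $|d\ff|^2+|d\uu|^2$. If $\rho(p)<2\varepsilon$, choose a good point within distance $2\varepsilon$ of $p$, with data $(v,\gamma)$ as in \eqref{good}. Then $x^*(p)$ lies within $C\varepsilon$ of the centers of both balls $\mathbb B_{\gamma(\pm\pi)}$. Define
\[
Y(p)=\tfrac12\big(\nabla t_{\gamma(\pi)}+\nabla t_{\gamma(-\pi)}\big)\big(x^*(p)\big)\in\R^{n+2}.
\]
By \eqref{good} and \eqref{hess}, $|Y-\nu^*|\leqslant C\varepsilon$.

Since $M$ is only immersed, we must check that $Y(p)$ does not depend on the choices. Let $(v',\gamma')$ be other data. Replacing them by $(-v',\gamma'(-\,\cdot))$ does not change the formula for $Y$, so we may assume $\langle v,v'\rangle\geqslant0$. Let two points $q,q'$ start at $p$, move along short paths to $\gamma(0),\gamma'(0)$, and then follow $\gamma(\tau),\gamma'(\tau)$ for $0\leqslant\tau\leqslant\pi$.

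During this motion the Euclidean distance between the centers of $\mathbb B_q$ and $\mathbb B_{q'}$ is at most $\frac{\sqrt2}2+C\varepsilon$. So their spherical midpoint lies in both balls. Its images under $\iota_q$ and $\iota_{q'}$ are two lifts of one path with the same initial point, and therefore coincide. Thus $\iota_{\gamma(\pi)}=\iota_{\gamma'(\pi)}$ on the connected intersection of their domains. The same argument applies at $-\pi$. Hence $Y$ is well defined and smooth on $\{\rho<2\varepsilon\}$.

\textbf{Step 3: integration.} Let $Z$ be the component of $Y$ tangent to $M$. As $\nu^*$ is normal to $M$, we have $|Z|\leqslant C\varepsilon$. Moreover,
\[
\langle\nabla_iZ,e_i\rangle=\langle dY(e_i),e_i\rangle+\langle Y,\lambda_i\nu-cx\rangle,\qquad dx^*(e_i)=(d_i\cs-\kappa_i\sn)e_i .
\]
This shows that $|\langle\nabla_iZ,e_i\rangle|\leqslant Cn$ for every $i$. If $d_i\leqslant\frac14$, the factor $d_i\cs-\kappa_i\sn$ is negative. The upper bound in \eqref{hess} then gives
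\begin{equation}\label{positive}
\langle\nabla_iZ,e_i\rangle\geqslant(d_i\cs-\kappa_i\sn)\frac{\cs}{\sn}+(c\,d_i\sn+\kappa_i\cs)-C\varepsilon
=\frac{d_i}{\sn}-C\varepsilon\geqslant2d_i-C\varepsilon .
\end{equation}

Suppose some $d_i$ takes a value $d_*\in[\frac1{25},\frac15]$ somewhere. Let
\[
\psi=n^{-25000(d-d_*)^2}.
\]
Then $|\psi|\leqslant n^C$ on $\Sigma_\varrho$, and $\psi\leqslant n^{-10}$ for real $d$ with $|d-d_*|\geqslant\frac1{50}$. By \eqref{hyp} and \eqref{divfree}, there is a constant $\mu'\geqslant1$ such that $\tr\psi(h)=\mu'+o(1)$ and $\dv\psi(h)=o(1)$ on all of $M$.

Put $\zeta=\max\{0,1-\rho/\varepsilon\}$. Its gradient vanishes almost everywhere on $\mathcal G$, and
\[
|\langle\psi(h)\nabla\zeta,Z\rangle|\leqslant\varepsilon^{-1}|Z|\max_i\psi_i(d_i^2+\kappa_i^2)^{1/2}\leqslant C .
\]
The divergence theorem, \eqref{positive} and Lemma \ref{circles} yield
\[
0=\frac1{\operatorname{Vol}(M)}\int_M\dv\big(\zeta\,\psi(h)Z\big)\geqslant(1-C\theta)\Big(\frac1{25}-C\varepsilon\Big)\mu'-C\theta-o(1).
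\]
This is impossible when $\varepsilon$ and $\theta$ are small.
\end{proof}

\subsection{Proof of Theorem \ref{end}}

By Lemma \ref{gap} and connectedness, there is $m\geqslant1$ such that $d_a<\frac1{25}$ for $a\leqslant m$ and $d_l>\frac15$ for $l>m$, everywhere on $M$. The indices $a,l$ keep these ranges below. If $m=n$, then \eqref{basic} and \eqref{simons} give $\nabla h=0$, which is excluded. So $m<n$.

\medskip
\textbf{Proof of (i).} Apply the second relation in \eqref{diff} in two ways. In the direction $e_l$, use the function equal to $(\,\cdot-\lambda_l)^{-2}$ near the first group of principal curvatures and to $0$ near the second. In the direction $e_a$, use the function equal to $(\,\cdot-\lambda_a)^{-2}$ near the second group and to $0$ near the first. Sum over $l$ and over $a$ respectively, and subtract. The terms quadratic in $\nabla h$ cancel, by the symmetry of $h_{ijk}$ and the identity
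\[
\frac{u^{-2}-v^{-2}}{u-v}+\frac1{u^2v}+\frac1{uv^2}=0 .
\]
What remains is an approximate Cartan identity:
\begin{equation}\label{cut}
0\approx\sum_{a,l}\frac{c+\lambda_a\lambda_l}{\lambda_a-\lambda_l}
=m\sum_l\frac{\kappa_l}{d_l}+\sum_{a,l}\frac{d_a(\kappa_l^2+c\,d_l^2)}{d_l(d_l-d_a)} .
\end{equation}

Now work at $p_0$. We have $\mu\leqslant m+5\eta^2I$, so $\mu\leqslant2m$. Also $n-m\leqslant5n\lambda$ by \eqref{basic}. Lemma \ref{weights} therefore gives
\[
\sum_l\big(\kappa_l^2/d_l^2+c\big)\leqslant6I+5nc\lambda\leqslant60m .
\]
Since $d_l-d_a\geqslant d_l/2$, equation \eqref{cut} implies $\sum_l\kappa_l/d_l\geqslant-120\sum_ad_a-O_*(\sigma)$.

Apply Lemma \ref{cartan} with $G=d^2$ near the first group and $G=\frac1{625}$ near the second. It gives
\[
O_*(\sigma)\geqslant\sum_ad_a\kappa_a+\frac1{625}\sum_l\frac{\kappa_l}{d_l}\geqslant\Big(\frac{24}{25}-\frac{120}{625}\Big)\sum_ad_a-O_*(\sigma).
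\]
So $\sum_ad_a\approx0$ at $p_0$. By \eqref{hyp} this holds at every point, and each $d_a$ is nonnegative. This proves (i).

\medskip
\textbf{Proof of (ii).} Let $\Pi$ be the projection onto the bundle $V$ spanned by the first $m$ principal directions. Let $W$ equal $D^{-1}$ on $V^\perp$ and $0$ on $V$. By (i), $D\Pi\approx0$, so \eqref{small} applies to $D\Pi$. Differentiating once and twice in a unit direction $v$, we obtain
\begin{equation}\label{blocks}
\begin{gathered}
\Pi(\nabla_vh)\Pi\approx0,\qquad\nabla_v\Pi\approx W(\nabla_vh)\Pi+\Pi(\nabla_vh)W,\\
\Pi(\nabla^2_{vv}h)\Pi\approx-2\Pi(\nabla_vh)W(\nabla_vh)\Pi .
\end{gathered}
\end{equation}

Follow a unit speed curve from $p$ whose velocity $e$ lies in $V$ and satisfies $\Pi\nabla_ee=0$. These conditions define a vector field on the compact unit sphere bundle of $V$, so the curve exists for all time. Primes denote covariant derivatives along it.

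The Codazzi equation says $(\nabla_vh)e=h'v$. Hence \eqref{blocks} gives $\Pi h'\approx0$, $\Pi'\approx0$ and $e'=\Pi'e\approx0$. Combining its last relation with \eqref{comm}, we get
\[
h''\approx-2h'Wh'-D\kappa(h).
\]
Also $W'=Wh'W-\Pi'W-W\Pi'\approx Wh'W$. For the operator $A=W\kappa(h)=W-\lambda(1-\Pi)$ it follows that
\[
A'\approx Wh'W,\qquad(Wh'W)'\approx-A .
\]
Thus, in a parallel frame, $A(\pi)\approx-A(0)$ and $\Pi(\pi)\approx\Pi(0)$.

The eigenvalues of $A$ on $V^\perp$ are $\kappa_l/d_l=1/d_l-\lambda\in[-1,5]$, in decreasing order. Let $q$ be the point reached at time $\pi$. Weyl's eigenvalue inequality, applied to $A(\pi)+10\Pi(\pi)$ and $-A(0)+10\Pi(0)$, proves (ii). \qed

\section{Proof of the main theorem}

Let $K=\lfloor C_0\log n\rfloor$. If $K\geqslant n$, the characteristic polynomial of $h$ is constant and there is nothing to prove. So, taking $C_0$ large, we may assume that $n$ and $K$ are as large as we need.

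Suppose that $M$ is not isoparametric. Put $a=\max\lambda_1$ and $b=-\min\lambda_n$. Choose $\nu$ so that $a\geqslant b$, and scale so that $c+a^2=1$. By \eqref{simons} we have $ab>c$, so $a^2>\frac12$. By minimality $b\geqslant a/n$. Thus
\[
\beta:=\sqrt{c+b^2}\in\Big[\frac1{2n},1\Big],\qquad\delta:=\max_i\osc_M\lambda_i\in(0,2].
\]

\subsection{The two sides of the hypersurface}

Let $\sigma_+$ be the supremum of $\osc\tr\Phi(h)$ over all holomorphic $\Phi$ with $|\Phi|\leqslant1$ on $\Sigma_\varrho$. Define $\sigma_-$ in the same way with $\Sigma_{\beta\varrho}$. After the appropriate scaling, these are the best constants in \eqref{hyp} for the normals $\nu$ and $-\nu$. Set $\sigma=\max\{\sigma_+,\sigma_-\}$.

\begin{lemma}\label{sides}
For any given $L$, if $C_0$ is large enough, then $\sigma=O_*(n^{-L}\delta)$. The constant implied in $O_*$ does not depend on $L$.
\end{lemma}

\begin{proof}
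We may assume $L$ large, and we put $\sigma_0=n^{-L}\delta$. If $Q$ is a polynomial of degree at most $K$, then $\tr Q(h)$ is constant. The range of each $\lambda_i$ is an interval in $\Sigma$ of length at most $\delta$. So Lemma \ref{walsh} gives
\[
\sigma_+\leqslant Cn\exp(-K/C)\,\delta\leqslant\sigma_0 .
\]
The same argument bounds $\sigma_-$ if $\beta\geqslant\frac1{100}$.

Let $\beta<\frac1{100}$. Apply Theorem \ref{end} with the normal $\nu$. It gives $\lambda_i=a+O_*(\sigma_0)$ for $i\leqslant m$. For $i>m$ we have
\[
\kappa_i/d_i=\lambda_i+(c+\lambda_i^2)/d_i\geqslant\lambda_i\geqslant-b .
\]
So part (ii) yields $\lambda_i\leqslant b+O_*(\sigma_0)$, and hence $|\lambda_i|\leqslant2\beta$ for $i>m$.

Consider the quadratic polynomial $y(s)=s(a-s)/\beta+5s$. It maps $[-2\beta,2\beta]$ into $[-3,3]$, and it maps the first $m$ principal curvatures into $[4,6]$. On the disc $|s|\leqslant3\beta$ it is univalent, with $|\beta y'-1|\leqslant\frac18$.

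Given $\Phi$ as in the definition of $\sigma_-$, apply Lemma \ref{walsh} on $y(\Sigma)$, with radius $\varrho/2$ and degree $\lfloor K/2\rfloor$. Use the function equal to $\Phi\circ y^{-1}$ near the part in $[-3,3]$ and to $0$ near the part in $[4,6]$. For the resulting $Q$, the trace of $Q(y(h))$ is constant. Therefore
\[
\osc\tr\Phi(h)\leqslant n^C\Big(\exp(-K/C)\,\delta+\max_{i\leqslant m}\osc\lambda_i\Big)=O_*(\sigma_0).\qedhere
\]
\end{proof}

We take $L$ so large that $\sigma\leqslant n^{-L_0}$ and that each quantity $O_*(\sigma)$ below is less than $n^{-10}$. Theorem \ref{end} then applies to both normals. Denote the two multiplicities by $m_+$ and $m_-$.

\subsection{Discussion on the focal distances}

Define $r_i\in(0,\ell)$ by $\ct r_i=\lambda_i$, where $\ell=\pi/\sqrt c$, and set $r_{i-n}=r_i-\ell$. Let $r_-<0<r_+$ be the solutions nearest to $0$ of $\ct r_+=a$ and $\ct r_-=-b$. Then $w:=r_+-r_-$ lies in $[1,4n]$. Put $\vartheta_+=\sqrt c\,r_+$.

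\begin{lemma}\label{lattice}
The number $g=2n/(m_++m_-)$ is an integer, and $m_+=m_-$ if $g$ is odd. At every point the angles $\sqrt c\,r_1,\dots,\sqrt c\,r_n$ agree, up to $O_*(\sigma)$, with the numbers
\[
\vartheta_++j\pi/g,\qquad0\leqslant j<g,
\]
repeated $m_+$ times for even $j$ and $m_-$ times for odd $j$. Moreover, $c^{-1/2}\leqslant2n^2$ and
\begin{equation}\label{tiny}
0<\sigma\leqslant\exp(-n^3).
\end{equation}
\end{lemma}

\begin{proof}
Let $(\bar r_i)_{i\in\mathbb Z}$ be the nondecreasing sequence in which $r_++jw$ occurs $m_+$ times for even $j$ and $m_-$ times for odd $j$. Index it so that $\bar r_0=r_-$ and $\bar r_1=r_+$. Then
\[
\bar r_i+\bar r_{m_++1-i}=2r_+,\qquad\bar r_i+\bar r_{1-m_--i}=2r_- .
\]
We claim that $r_i\approx\bar r_i$ on $M$ for $1-n\leqslant i\leqslant n$. For $1-m_-\leqslant i\leqslant m_+$ this is Theorem \ref{end}(i). We continue by induction on $|i-\frac12|$.

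Let $i>m_+$ and $p\in M$. Since $\kappa_i/d_i=\ct(r_i-r_+)$, Theorem \ref{end}(ii) provides $q$ such that
\[
\ct s\approx\ct s',\qquad s=r_i(p)-r_+,\quad s'=r_+-r_{m_++1-i}(q).
\]
Both $s$ and $s'$ lie in $(0,\ell)$, where $|\ct's|\geqslant s^{-2}$. So $1/s\approx1/s'$. By induction $s'\leqslant Cn^2$, whence $s\approx s'$ and $r_i(p)\approx\bar r_i$. For $i\leqslant-m_-$ we use the other normal and the index $1-m_--i$. The errors add up over at most $n$ steps, and the claim follows.

For $1\leqslant i\leqslant n$, the differences $\bar r_i-\bar r_{i-n}$ are multiples of $w$ and are all $\approx\ell$. So they equal $gw$ for one integer $g$, with $1\leqslant g\leqslant n$. Thus the lists $(\bar r_1,\dots,\bar r_n)$ and $(\bar r_{1-n},\dots,\bar r_0)$ are translates of each other. In each, the first value occurs exactly $m_+$ times and the last exactly $m_-$ times.

If $g$ is odd, the last value of the first list gives $m_-\leqslant m_+$, and the first value of the second list gives $m_+\leqslant m_-$. In all cases $2n=g(m_++m_-)$. The relation $\ell\approx gw\leqslant4n^2$ gives the assertions about the angles and about $c$.

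Since $|d\lambda_i/dr_i|=c+\lambda_i^2\leqslant1$, we have proved that $\delta=O_*(\sigma)$. In particular $\sigma>0$. With $\sigma_0=n^{-L}\delta$, Lemma \ref{sides} now gives
\[
\delta\leqslant\big(n\log(3+1/\sigma_0)\big)^Cn^{-L}\delta .
\]
For large $L$ this forces $\sigma_0\leqslant\exp(-n^4)$, and \eqref{tiny} follows.
\end{proof}

This fixes $L$. It remains to bound $g$ and to rule out the very small range \eqref{tiny}.

\subsection{The polynomial \texorpdfstring{$P$}{P}}

In this subsection we return to the unit sphere. There $|\lambda_i|\leqslant2n^2$, so Lemma \ref{analytic} still applies. Put
\[
c_g=\tfrac12g^2(m_--m_+),\qquad\zeta=\exp(-n).
\]

\begin{lemma}\label{poly}
There is a homogeneous polynomial $P$ of degree $g$ on $\R^{n+2}$ whose restriction $f$ to $\Sp^{n+1}$ satisfies
\begin{equation}\label{CM}
\big\||\nabla f|^2-g^2(1-f^2)\big\|_{C^2}\leqslant\zeta^4,\qquad|\Delta f+g(g+n)f-c_g|\leqslant\zeta^4 .
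\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: a local solution.} Fix $p\in M$ and put $X=x\circ\exp_p$ and $N=\nu\circ\exp_p$. Along a unit speed geodesic, $x$, $\nu$ and a parallel frame solve a linear differential equation whose coefficients are affine in $h(\tau)$. By Lemma \ref{analytic}, they extend holomorphically and are bounded by $2$ for $|\tau|\leqslant n^{-C}$.

So the homogeneous Taylor terms of degree $k$ of $X$ and $N$ are bounded by $2(n^C|v|)^k$ for real $v$. By polarization the same holds for complex $v$, with a larger $C$. Hence $X$ and $N$ are holomorphic and bounded on a complex ball of radius $n^{-C}$.

The map
\[
(v,s,t)\mapsto y=t\big(\cos s\,X(v)+\sin s\,N(v)\big)
\]
has isometric differential at $(0,0,1)$, and its second derivatives nearby are at most $n^C$. It therefore has a holomorphic inverse on a complex ball of radius $n^{-C}$ about $x(p)$, with $|s|,|t-1|\leqslant1/n$. On this ball define the bounded holomorphic function
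\[
F(y)=t^g\cos\big(g(\vartheta_+-s)\big).
\]
At real points, $t=|y|$ and $s$ is the signed distance from $y/|y|$ to this piece of $M$. So $F$ is homogeneous of degree $g$, and $|\nabla F|^2=g^2|y|^{2g-2}$.

The spherical Laplacian of $s$ is $-\sum_i\cot(\vartheta_i-s)$, where the $\vartheta_i$ are the angles of Lemma \ref{lattice}. With $\tau=\vartheta_+-s$, that lemma gives
\[
\sum_i\cot(\vartheta_i-s)\approx\frac g2\Big(m_+\cot\frac{g\tau}2-m_-\tan\frac{g\tau}2\Big).
\]
It follows that $u:=\Delta F-c_g|y|^{g-2}\approx0$ at real points.

Shrink the real ball by a fixed factor. By \eqref{tiny}, Lemma \ref{interp} and polarization, the derivatives of $u$ of order at most $2g$ are bounded there by $n^{Cn}\exp(-n^3)$. By Cauchy's estimate, those of $F$ are bounded by $n^{Cn}$.

\textbf{Step 2: M\"unzner's computation, with errors.} Let $\alpha=c_g/(g(g+n))$ and $G=F-\alpha|y|^g$. Then $\alpha=0$ if $g$ is odd, and
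\[
\Delta G=u,\qquad|\nabla G|^2=g^2(1-\alpha^2)|y|^{2g-2}-2\alpha g^2|y|^{g-2}G .
\]
We have $\Delta^g|y|^{2g-2}=0$ and $\Delta(|y|^{2k}G)=2k(2k+n+2g)|y|^{2k-2}G+|y|^{2k}u$. So every term of $\Delta^g|\nabla G|^2$ contains $u$ or one of its derivatives. On the other hand,
\[
\Delta^g|\nabla G|^2=2^g|\nabla^{g+1}G|^2+\sum_{k=1}^g2^k\Delta^{g-k}\langle\nabla^kG,\nabla^ku\rangle .
\]
Consequently $|\nabla^{g+1}F|=|\nabla^{g+1}G|\leqslant n^{Cn}\exp(-n^3/2)$ on the real ball.

Let $P$ be the homogeneous polynomial of degree $g$ with $\nabla^gP=\nabla^gF(x(p))$. By Euler's relation, $P$ is the Taylor polynomial of $F$ of degree $g$ at $x(p)$. So the polynomials
\[
|\nabla P|^2-g^2|y|^{2g-2},\qquad\Delta P-c_g|y|^{g-2}
\]
are bounded by $n^{Cn}\exp(-n^3/2)$ on a ball of radius $n^{-C}$. Their degrees are less than $2n$. Chebyshev's and Markov's inequalities on lines give a bound of the same form on $|y|\leqslant2$, for these polynomials and their first two derivatives. Restricting to the sphere proves \eqref{CM}.
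\end{proof}

\begin{lemma}\label{six}
We have $g\leqslant6$.
\end{lemma}

\begin{proof}
Suppose $g>6$. By \eqref{CM}, $|f|\leqslant1+\zeta^4$. So by Markov's inequality the first three derivatives of $f$ are bounded by $n^C$. At a maximum point, $f$ is within $\zeta^4$ of $1$ or of $-1$. In the second case $\Delta f$ would be close to $g^2(m_-+1)>0$, which is impossible. Thus $U=\{f>1-\zeta^2\}$ is nonempty.

On $U$ we have $|\nabla f|\leqslant2g\zeta$. Let $\mathcal H=\nabla^2f$. Differentiating the first relation of \eqref{CM}, and using the second, we find on $U$ that
\[
|\mathcal H\nabla f+g^2f\nabla f|\leqslant\zeta^4,\quad\mathcal H^2+g^2\mathcal H=O(n^C\zeta),\quad\tr\mathcal H=-g^2(m_++1)+O(n^C\zeta).
\]
So exactly $m_++1$ eigenvalues of $\mathcal H$ are $-g^2+O(n^C\zeta)$, and the others are $O(n^C\zeta)$. Let $Q$ be the projection onto the bundle $E$ belonging to the first group. Then $|\nabla Q|\leqslant n^C$, and the section $Z=Q\nabla f$ of $E$ satisfies
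\begin{equation}\label{ridge}
\nabla Z=-g^2Q+O(n^C\zeta).
\end{equation}
Hence $\Gamma_+=Z^{-1}(0)$ is a submanifold of dimension $n-m_+$, whose tangent spaces are within $O(n^C\zeta)$ of $E^\perp$. On $\Gamma_+$ we have $|\mathcal H\nabla f|\leqslant n^C\zeta|\nabla f|$. This gives $|\nabla f|\leqslant\zeta^4$ and then $|f-1|\leqslant\zeta^4$. In particular $\Gamma_+$ is compact.

The exponential map of the sphere is a local diffeomorphism on the vectors of $E|_{\Gamma_+}$ of length at most $\zeta$. Along each unit speed ray in $E|_{\Gamma_+}$ we have $f'(0)=0$, and $f''=-g^2+O(n^C\zeta)$ on $[0,\zeta]$. So $f$ decreases along the ray and crosses the level $1-\zeta^2/2$ once, transversally. The vectors up to this crossing form a smooth ball bundle $\mathcal D$ over $\Gamma_+$.

The map $\exp:\mathcal D\to\{f\geqslant1-\zeta^2/2\}$ is a local diffeomorphism of compact manifolds with boundary. The number of preimages is thus constant on each component of the target. Each component contains an interior maximum of $f$, and this point lies in $\Gamma_+$. By \eqref{ridge}, $Z(\exp v)\ne0$ for $0\ne v\in\mathcal D$, so a point of $\Gamma_+$ has exactly one preimage. Therefore the map is a diffeomorphism.

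In the same way, $\{f\leqslant-1+\zeta^2/2\}$ is a ball bundle over a closed manifold $\Gamma_-$ of dimension $n-m_-$. Between these two sets $f$ has no critical points. So $f^{-1}(0)$ divides the sphere into ball bundles over $\Gamma_\pm$. It is connected, because it is a deformation retract of the complement of $\Gamma_+\cup\Gamma_-$, and these have codimension at least two. Theorem \ref{munzner} now gives $g\leqslant6$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Return to the scaling $c+a^2=1$. By Lemmas \ref{lattice} and \ref{six}, there are $g\leqslant6$ points of $\Sigma$, at mutual distances at least $n^{-C}$, such that every principal curvature lies within $O_*(\sigma)$ of one of them.

Let $\Phi$ be one of the functions in the definition of $\sigma_+$ or $\sigma_-$. Let $Q$ be the Hermite polynomial, of degree at most $11$, which agrees with $\Phi$ to first order at these $g$ points. Its coefficients are bounded by $n^C$, so
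\[
|\Phi(\lambda_i)-Q(\lambda_i)|\leqslant\big(n\log(1/\sigma)\big)^C\sigma^2 .
\]
Since $K\geqslant11$, the function $\tr Q(h)$ is constant. Taking the supremum over $\Phi$, we obtain
\[
\sigma\leqslant\big(n\log(1/\sigma)\big)^C\sigma^2 .
\]
For large $n$ this contradicts \eqref{tiny}. Hence $M$ is isoparametric, and the list of values of $S$ follows from \cite{M2,PT}. \qed

\end{document}
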